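\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Kc}{\mathcal K_J^c}
\newcommand{\Kt}{\mathcal K_J^t}
\newcommand{\Nc}{\mathcal N_J^c}
\newcommand{\Nt}{\mathcal N_J^t}
\newcommand{\PJ}{\mathcal P_J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Almost K\"ahler cones of tamed $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Nakai--Moishezon and Kleiman type criteria for every tamed almost complex structure on every closed $4$-manifold, with no condition on $b^+$. We also settle the question, raised by Li and Zhang, of whether the almost K\"ahler cone is a component of the set of numerically positive classes. This holds when $h_J^-=b^+-1$. Otherwise it is equivalent to an explicit condition on the curve cone, and it fails arbitrarily close to every K\"ahler surface with $p_g>0$. The main tool is a Siu type decomposition, which extracts $J$-holomorphic curves from the currents that obstruct compatibility.
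\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected $4$-manifold, oriented by a smooth almost complex structure $J$. A closed $2$-form $\Omega$ \emph{tames} $J$ if $\Omega(v,Jv)>0$ for all $v\ne0$, and is \emph{compatible} with $J$ if it is also $J$-invariant. We call $J$ \emph{tamed}, respectively \emph{almost K\"ahler}, when such a form exists. The classes of these forms make up the tamed cone $\Kt$ and the almost K\"ahler cone $\Kc$.

Let $H_J^+$ and $H_J^-$ consist of the classes of closed invariant and closed anti-invariant $2$-forms, and put $h_J^-=\dim H_J^-$. By \cite{DLZ}, $H^2(M;\R)=H_J^+\oplus H_J^-$. The sum is orthogonal and $H_J^-$ is positive definite, so $H_J^+$ has signature $(b^+-h_J^-,b^-)$. The convex cones $\Kc$ and $\Kt$ are open in $H_J^+$ and $H^2(M;\R)$ respectively.

A \emph{curve} is an irreducible $J$-holomorphic subvariety $C$, in the sense of \cite[Section 2.1]{LZ}. We use the same letter for its Poincar\'e dual, which lies in $H_J^+$, and call $C$ \emph{negative} if $C^2<0$. Let $A_J$ be the convex cone generated by the curves, and set
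\begin{align*}
A_J^\vee&=\{a\in H_J^+ : a\cdot C\ge0\text{ for every curve }C\},\\
\PJ&=\{a\in H_J^+ : a^2>0,\ a\cdot C>0\text{ for every curve }C\}.
\end{align*}

Donaldson \cite{D2} asked whether a tamed $J$ must be almost K\"ahler. Taubes \cite{T1,T2} showed this for generic $J$ when $b^+=1$, and Li and Zhang \cite{LZ} for all $J$ on $S^2$-bundles over $S^2$ and many $J$ on other rational manifolds. A recent preprint of OpenAI \cite{OA} proves it in general. It remains to say which classes are almost K\"ahler. Guided by the K\"ahler case \cite{Bu,La}, Li and Zhang asked the following \cite[Question 1.4 and its footnote]{LZ}.

\begin{question}\label{Q}
Let $J$ be almost K\"ahler. Is $\Kc=\PJ$ when $b^+=1$? For arbitrary $b^+$, is $\Kc$ a connected component of $\PJ$?
\end{question}

They obtained a positive answer for $S^2$-bundles over $S^2$ and for their ``good'' structures. Zhang \cite{Z} treated $\mathbb{CP}^2\#k\overline{\mathbb{CP}^2}$ with $k\le9$ and minimal ruled surfaces with a negative curve. Wang, Wang and Zhu \cite[Theorem 5.1]{WWZ} state a Nakai--Moishezon criterion under the hypothesis $h_J^-=b^+-1$, using the method of \cite{TWZZ}. Parts of that method have been questioned (see \cite[Section 1]{OA}), and we do not use it.

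Our main theorem has no hypothesis on $b^+$ or $h_J^-$. Put
$$\Nc=\overline{\Kc},\qquad \Nt=\overline{\Kt}\cap H_J^+ .$$

\begin{theorem}\label{main}
Let $J$ be tamed.
\begin{enumerate}
\item A class $a\in H_J^+$ lies in $\Kc$ if and only if it pairs positively with every negative curve and with every nonzero class in $\Nt$.
\item A class $a\in H^2(M;\R)$ lies in $\Kt$ if and only if it pairs positively with every negative curve and with every nonzero class in $\Nc$.
\end{enumerate}
\end{theorem}

The idea of testing compatibility against the closure of the invariant taming classes appears in the revised version of \cite{OA}. The point of Theorem \ref{main} is that all remaining obstructions are curves. This leads to a complete answer to Question \ref{Q}.

\begin{theorem}\label{answer}
Let $J$ be tamed by $\Omega$.
\begin{enumerate}
\item If $h_J^-=b^+-1$, then $\Kc$ is a component of $\PJ$. It consists of the $a\in H_J^+$ with $a^2>0$, $a\cdot[\Omega]>0$ and $a\cdot C>0$ for all negative curves $C$. If $b^+=1$, then $\Kc=\Kt=\PJ$.
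\item If $h_J^-<b^+-1$, then $\Kc$ is a component of $\PJ$ if and only if $\PJ$ is open in $H_J^+$ and $A_J^\vee\subset\overline{A_J}$. In that case $\Kc=\PJ$.
\item Both outcomes in (2) occur. The complex structure of any K\"ahler surface with $p_g>0$ is a $C^\infty$ limit of almost K\"ahler structures for which $\Kc$ is not a component of $\PJ$.
\end{enumerate}
\end{theorem}

Part (1) contains the results of \cite{LZ,Z} quoted above, and gives an independent proof of the criterion for classes stated in \cite{WWZ}. In Section \ref{nocurves} we show that in general $H_J^+$ and the $J$-holomorphic curves do not determine $\Kc$ at all. The curves of nearby structures do. Let $A_J^\epsilon\subset H^2(M;\R)$ be the closed convex cone generated by all $J'$-holomorphic curves, for all smooth almost complex structures $J'$ with $\|J'-J\|_{C^0}<\epsilon$. Put $\widehat A_J=\bigcap_{\epsilon>0}A_J^\epsilon$.

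\begin{theorem}\label{kleiman}
If $J$ is tamed, then $\Kt$ is the set of classes that pair positively with every nonzero element of $\widehat A_J$.
\end{theorem}

With Theorem \ref{main}(1), this expresses both cones in terms of pseudoholomorphic curves. Cattalani \cite{Ca1} has a related description of $\Kt$ by coarsely holomorphic curves.

Theorem \ref{main} also gives the optimal inflation statement with $J$ fixed. The known $J$-tame inflation \cite{Mc,Bus,CPP} is along embedded curves. Here the curves may have any singularities and intersections, and compatibility is preserved.

\begin{cor}\label{inflation}
Let $a\in\Kc$, let $C_1,\dots,C_k$ be curves, and let $t_i\ge0$. Then $a'=a+\sum t_iC_i$ lies in $\Kc$ if and only if $a'\cdot C_i>0$ for all $i$. The same holds for $\Kt$.
\end{cor}

The obstructions to compatibility are closed currents $T=P+Q$ with $P$ positive and $Q$ anti-invariant. Normalized so that $[T]\in H_J^+$, we call them \emph{admissible}. All the results above come from the following decomposition, in which $J$ need not be tamed and $P$ need not be closed.

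\begin{theorem}\label{siu}
Let $T=P+Q$ be admissible, and let $\theta$ be the density function of $P$. Then $Q\in L^2$ and
$$T=\sum_i a_i[C_i]+R,\qquad R=\mathbf 1_{\{\theta=0\}}P+Q,$$
where the $C_i$ are at most countably many curves, $a_i>0$, and the sum converges in mass. The current $R$ is admissible, and
$$[R]\cdot[T']\ge (Q,Q')_{L^2}\quad\text{for every admissible }T'=P'+Q'.$$
\end{theorem}

For closed positive currents on complex manifolds such a decomposition is due to Siu \cite{Siu}. See \cite{DNN} for pluriharmonic currents, and \cite[Appendix B]{TWZZ} for a discussion of closed positive currents on tamed $4$-manifolds. The inequality is related to the energy inequality of \cite{FS} and the positivity theorem of \cite{Ca2}.

Our analysis owes much to \cite{OA}. That paper proves quadratic mass growth, the $L^2$ bound on $Q$ and an angular estimate for null-homologous $T$. It then shows that $\mathbf 1_{\{\theta>0\}}P$ is closed, by playing an angular error against a transverse one. We reprove the estimates for arbitrary $[T]$, so that nothing depends on that preprint. The new step is to show that $f(\theta)P$ is closed for \emph{every} $C^1$ function $f$ with $f(0)=0$. Dividing $P$ by its own density then produces integral cycles, and these are curves by a theorem of Rivi\`ere and Tian.

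Section 2 introduces admissible currents and bounds their mass. Section 3 computes their intersection numbers, and Section 4 proves Theorem \ref{siu}. The cones are studied in Section 5.

\section{Admissible currents}

In this section we express both cones by duality and prove the basic mass bound.

\subsection{Conventions}
Fix a $J$-invariant metric $g$ with fundamental form $F=g(J\cdot,\cdot)$, and use it to identify vectors with covectors. We write $\la\cdot,\cdot\ra$ for the pointwise inner product, $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm, and $\varphi^-$ for the anti-invariant part of a $2$-form $\varphi$. The self-dual forms are spanned by $F$ and the anti-invariant forms. A complex line $\ell\subset T_xM$ is identified with $e\wedge Je$, where $e\in\ell$ is a unit vector. Thus
\begin{equation}\label{line}
|\ell|=1,\qquad \ell+*\ell=F .
\end{equation}
Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $J$, $g$ and the given currents, but not on points of $M$ or on the small scales $r,t$.

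A current is a distributional $2$-form $T$, acting by $T(\varphi)=(T,\varphi)$. It is \emph{closed} if it kills exact forms. Its class is then defined by $[T]\cdot[\varphi]=T(\varphi)$ for closed $\varphi$. A current $P$ is \emph{positive} if it is nonnegative on all forms that are nonnegative on complex lines. It is then invariant and has measure coefficients. Diagonalizing these, we write
$$P(\varphi)=\int\la\varphi,\ell\ra\,d\lambda(\ell)$$
for a finite measure $\lambda$ on the bundle of complex lines. The projection $\mu$ of $\lambda$ to $M$ is the \emph{trace} of $P$. Functions on $M$ are also regarded as functions on this bundle.

\begin{definition}
A closed current $T=P+Q$ is \emph{admissible} if $P$ is positive, $Q$ is anti-invariant, and $Q$ kills all closed anti-invariant forms.
\end{definition}

The last condition says that $[T]\in H_J^+$. Closed positive currents, such as the current of integration $[C]$ over a curve, are admissible with $Q=0$.

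\subsection{Separation}
Following \cite{Le,OA}, consider the operator $L\psi=(dd^*\psi)^-$ on anti-invariant forms. These forms are self-dual, so $L\psi=\frac12(\Delta\psi)^-$, where $\Delta$ is the Hodge Laplacian. Hence $L$ is self-adjoint and elliptic with scalar symbol, and $\ker L$ consists of the closed anti-invariant forms. Let $H$ be the projection onto $\ker L$ and $G$ the Green operator, so that $LG=1-H$ and $GH=0$. Testing an admissible $T$ on $dd^*G\psi$ gives
\begin{equation}\label{QP}
Q(\psi)=-P(dd^*G\psi)\qquad\text{for anti-invariant }\psi .
\end{equation}
In particular, $T\ne0$ implies $P\ne0$. So a nonzero admissible current is positive on every compatible form. The converse is the argument of Sullivan and Harvey--Lawson \cite{Su,HL}; see also \cite{LZ0,OA}.

\begin{lemma}\label{HB}
(1) If an affine subspace $V\subset H_J^+$ misses $\Kc$, there is a nonzero admissible $T$ with $[T]\cdot v\le0$ for all $v\in V$.

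(2) If $a\notin\Kt$, there is a nonzero closed positive $T$ with $[T]\cdot a\le0$.
\end{lemma}

\begin{proof}
(1) Let $W$ be the affine space of closed invariant forms with class in $V$. It misses the open cone of positive invariant forms. By the Hahn--Banach theorem there is a nonzero positive current $P$ with $P\le0$ on $W$. Then $P$ is constant on $W$, so it kills exact invariant forms. Define an anti-invariant current $Q$ by \eqref{QP}. It kills $\ker L$. For a $1$-form $\alpha$, the form $\psi=(d\alpha)^-$ satisfies $H\psi=0$, so $d\alpha-dd^*G\psi$ is exact and invariant. Therefore
$$(P+Q)(d\alpha)=P(d\alpha-dd^*G\psi)=0,$$
and $T=P+Q$ is as required.

(2) In the space of all $2$-forms, separate the closed forms in $a$ from the open cone of forms positive on complex lines.
\end{proof}

\subsection{The local mass bound}
Fix $x\in M$. Let $\rho$ be the distance from $x$, and put $s=\rho^2/2$ and $u=ds$, so that $|u|^2=2s$. Within the injectivity radius,
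$$d(Ju)=2F+\eta,$$
where $\eta$ is smooth and vanishes at $x$. Given a complex line $\ell$, let $u^\perp$ be the component of $u$ normal to $\ell$. The form $u\wedge Ju$ is invariant, and $\la u\wedge Ju,\ell\ra=2s-|u^\perp|^2$. Testing an admissible $T$ on $d(f(s)Ju)$, for $f$ of small support, gives
\begin{equation}\label{radial}
\int\big(2f+2sf'-f'|u^\perp|^2\big)\,d\lambda=-T(f\eta).
\end{equation}

\begin{lemma}\label{growth}
The trace of an admissible current satisfies $\mu(B_r(x))\lesssim r^2$.
\end{lemma}

\begin{proof}
Take $f=\chi(s)/(s+r^2)$, where $\chi$ is a fixed nonincreasing cutoff equal to $1$ near $0$. Then $f'\le0$ and
$$2f+2sf'=\frac{2\chi r^2}{(s+r^2)^2}+O(1).$$
So for small $r$ the left side of \eqref{radial} is at least $\frac12r^{-2}\mu(B_r(x))-O(1)$.

Put $\psi=f\eta^-$. We have $|f\eta|\lesssim(\rho+r)^{-1}$ and $|\nabla\psi|\lesssim(\rho+r)^{-2}$. Thus $\psi$ is bounded in $L^{8/3}$, and $G\psi$ is bounded in $W^{2,8/3}\subset C^{1/2}$. Fix $y\in M$ and let $\delta=\rho(y)+r$. Work in a trivialization over a ball about $y$ whose radius is a small fixed multiple of $\delta$. There $w=G\psi-(G\psi)(y)$ satisfies
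$$|w|\lesssim\delta^{1/2},\qquad |Lw|\lesssim\delta^{-1},\qquad|\nabla Lw|\lesssim\delta^{-2}.$$
The scaled interior Schauder estimate gives $|dd^*G\psi|(y)\lesssim\delta^{-3/2}$. Now \eqref{QP} and \eqref{radial} yield
$$r^{-2}\mu(B_r(x))\lesssim\int(\rho+r)^{-3/2}\,d\mu$$
for small $r$.

Fix $r_1>0$ and let $m=\sup_{r\ge r_1}r^{-2}\mu(B_r(x))<\infty$. For $r\ge r_1$ and any $\epsilon>0$, a sum over dyadic shells bounds the last integral by a constant times $\epsilon^{1/2}m+\epsilon^{-3/2}\mu(M)$. Radii bounded away from $0$ contribute $O(1)$ to $m$. Taking $\epsilon$ small and fixed, we obtain a bound for $m$ independent of $r_1$ and $x$.
\end{proof}

\section{Intersections of admissible currents}

We compute $[T]\cdot[T']$ by smoothing with the heat flow. The formula has a nonnegative main term and an error that is controlled by the density.

\subsection{Heat regularization}
Let $K_t(x,y)$ and $p_t(x,y)$ be the heat kernels on $2$-forms and on functions. Let $\rho=\rho(x,y)$ be the distance, and let $\Pi$ be parallel transport from $y$ to $x$ along a measurably chosen minimal geodesic. The short time expansion \cite[Chapter 2]{BGV} and the Gaussian bound give, for small $t$ and $j=1,2$,
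\begin{gather}
|K_t-p_t\Pi|\lesssim t(p_{2t}+1),\qquad \rho^jp_t\lesssim t^{j/2}(p_{2t}+1),\label{heat1}\\
t^{-2}\mathbf 1_{\{\rho<2\sqrt t\}}\lesssim p_t\lesssim t^{-2}e^{-\rho^2/5t}.\label{heat2}
\end{gather}
Write $P_t,Q_t,\mu_t$ for the images of $P,Q,\mu$ under $e^{-t\Delta}$. By Lemma \ref{growth} and \eqref{heat2}, $\mu_t\lesssim t^{-1}$. Hence
\begin{equation}\label{mut}
\|\mu_t\|^2=\int\mu_{2t}\,d\mu\lesssim t^{-1},\qquad \|P_t\|\lesssim t^{-1/2}.
\end{equation}
So $\sqrt t\,\mu_t$ is bounded in $L^2$ and tends to $0$ in $L^1$. It therefore tends to $0$ weakly in $L^2$:
\begin{equation}\label{weak}
\sqrt t\int_M|V|\,\mu_t\,dV_g\longrightarrow0\qquad\text{for every }V\in L^2 .
\end{equation}

Let $T=P+Q$ and $T'=P'+Q'$ be admissible. The smooth closed form $*e^{-t\Delta}T'$ represents $[T']$, so $[T]\cdot[T']=T(*e^{-t\Delta}T')$. For complex lines $\ell$ at $x$ and $\ell'$ at $y$, \eqref{line} gives
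$$\la\ell,*\Pi\ell'\ra=\tfrac12\la F,\Pi F\ra-\la\ell,\Pi\ell'\ra=\tfrac12|\ell-\Pi\ell'|^2-\tfrac14|F-\Pi F|^2,$$
and the last term is $O(\rho^2)$. Define
$$\mathcal A_t(T,T')=\frac12\iint p_t(x,y)\,|\ell-\Pi\ell'|^2\,d\lambda(\ell)\,d\lambda'(\ell')\ \ge0 .$$
The currents $Q,Q'$ are self-dual, and $\iint p_{2t}\,d\mu\,d\mu'=(\mu_t,\mu'_t)$. So \eqref{heat1} yields
\begin{equation}\label{formula}
\begin{split}
[T]\cdot[T']={}&\mathcal A_t(T,T')+(Q_{t/2},Q'_{t/2})+P(Q'_t)+P'(Q_t)\\
&+O\big(t(\mu_t,\mu'_t)+t\big).
\end{split}
\end{equation}

\subsection{The energy bound}

\begin{prop}\label{energy}
If $T=P+Q$ is admissible, then $Q\in L^2$ and
\begin{equation}\label{angular}
\iint_{\rho<2r}|\ell-\Pi\ell'|^2\,d\lambda(\ell)\,d\lambda(\ell')\lesssim r^4 .
\end{equation}
\end{prop}

\begin{proof}
Let $q(t)=\|Q_t\|$, a nonincreasing function. By \eqref{formula} and \eqref{mut},
\begin{equation}\label{en1}
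\mathcal A_t(T,T)+q(t/2)^2\lesssim1+|P(Q_t)| .
\end{equation}
Since $|P(Q_t)|=|(P_{t/2},Q_{t/2})|\lesssim t^{-1/2}q(t/2)$, we get $q(t)\lesssim t^{-1/2}$. Thus $Y(t)=\int_0^tq$ is finite.

Next we improve the bound on $P(Q_t)$. As $Q_t$ is self-dual, $P(Q_t)=\frac12\int v_t\,d\mu$ with $v_t=\la F,Q_t\ra$. By the Weitzenb\"ock formula, $(\partial_t+\Delta)v_t=BQ_t$ for a fixed first order differential operator $B$. Also $v_t\to\la F,Q\ra=0$ as distributions when $t\to0$. Duhamel's formula gives
$$\int v_t\,d\mu=\int_0^t(BQ_\tau,\mu_{t-\tau})\,d\tau .$$
Recall that $e^{-t\Delta}:L^2\to W^{1,2}$ has norm $O(t^{-1/2})$. For $\tau<t/2$ we move $B$ to the other factor, and the integrand is $O(q(\tau)/t)$ by \eqref{mut}. For $\tau>t/2$ it is $O\big(t^{-1/2}q(t/4)(t-\tau)^{-1/2}\big)$. Since $q(t/4)\le4Y(t)/t$, we conclude that
$$|P(Q_t)|\lesssim Y(t)/t .$$

By \eqref{en1}, $q(t)\lesssim1+(Y(t)/t)^{1/2}$. Integrating, and using that $Y$ is nondecreasing, we find $Y(t)\lesssim t+(tY(t))^{1/2}$. Hence $Y(t)\lesssim t$, and the left side of \eqref{en1} is bounded. This shows $Q\in L^2$. Taking $t=r^2$ in \eqref{heat2} gives \eqref{angular}.
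\end{proof}

In particular $T$ has measure coefficients, so it kills $d\alpha$ for every $C^1$ form $\alpha$. Moreover,
\begin{equation}\label{ball}
\mu(B_r(x))+\int_{B_r(x)}|Q|\,dV_g\lesssim r^2 .
\end{equation}

\subsection{Density and diffuse currents}
Let $\kappa(\tau)=\frac2\pi\max(1-\tau,0)^3$. This is a $C^2$ function with $\int_{\R^2}\kappa(|z|^2/2)\,dz=1$. With $s$ and $u$ centered at $x$ as before, put
$$\Theta_r(x)=r^{-2}\int\kappa(s/r^2)\,d\mu,\qquad E_r(x)=r^{-4}\int|\kappa'(s/r^2)|\,|u^\perp|^2\,d\lambda .$$
The integrands are supported in $B_{2r}(x)$, and both functions are uniformly bounded by Lemma \ref{growth}.

\begin{lemma}\label{density}
At every $x$, the limit $\theta(x)=\lim_{r\to0}\Theta_r(x)$ exists, and $E_r(x)\to0$.
\end{lemma}

\begin{proof}
Apply \eqref{radial} with $f=r^{-2}\kappa(s/r^2)$. By \eqref{ball}, $T(f\eta)=O(r)$, so
$$r\,\partial_r\Theta_r(x)=E_r(x)+O(r).$$
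Since $\Theta_r$ is bounded and $E_r\ge0$, the limit exists and $E_r(x)/r$ is integrable near $r=0$. As $|\kappa'|$ is nonincreasing, $E_r\le16E_{r'}$ for $r\le r'\le2r$. Hence $E_r(x)\lesssim\int_r^{2r}E_{r'}(x)\,dr'/r'\to0$.
\end{proof}

We call the bounded Borel function $\theta$ the \emph{density} of $P$. It vanishes at $x$ exactly when $\mu(B_r(x))=o(r^2)$. We say that $T$ is \emph{diffuse} if $\theta=0$ $\mu$-almost everywhere.

\begin{prop}\label{positivity}
If $T$ and $T'$ are admissible and $T$ is diffuse, then $[T]\cdot[T']\ge(Q,Q')$.
\end{prop}

\begin{proof}
Let $t\to0$ in \eqref{formula}. The first term on the right is nonnegative, and the second tends to $(Q,Q')$.

Since $|(\Pi\ell)^-|\lesssim\rho$, \eqref{heat1} gives $|(P_t)^-|\lesssim\sqrt t\,(\mu_{2t}+1)$. So $P(Q'_t)=((P_t)^-,Q')\to0$ by \eqref{weak}. Likewise $P'(Q_t)\to0$.

Finally, $t\mu_{2t}$ is bounded, and by \eqref{heat2} it tends to $0$ wherever $\theta=0$. Thus $t\|\mu_t\|^2=\int t\mu_{2t}\,d\mu\to0$. As $t\|\mu'_t\|^2$ is bounded, $t(\mu_t,\mu'_t)\to0$.
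\end{proof}

\section{Subvarieties from currents}

We now prove Theorem \ref{siu}. Fix an admissible current $T=P+Q$.

\subsection{The density is constant along the current}
For a complex line $\ell$ at $x$, let $\nabla^\ell\Theta_r$ be the restriction of $d\Theta_r(x)$ to $\ell$. We will use the following consequence of \eqref{heat2} and \eqref{weak}:
\begin{equation}\label{Qsmall}
\int_M|Q(y)|\;r^{-3}\mu(B_{2r}(y))\,dV_g(y)\longrightarrow0 .
\end{equation}

\begin{lemma}\label{tangential}
$\int|\nabla^\ell\Theta_r|\,d\lambda(\ell)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Fix $\ell$ at $x$ and a unit vector $e\in\ell$. For $y$ near $x$ let $w=\Pi u=\exp_x^{-1}(y)$. The derivative of $s$ with respect to $x$ is $-w$, and $\la w\wedge e,\ell\ra=-\la w,Je\ra$. Hence
\begin{equation}\label{t1}
d\Theta_r(Je)=r^{-4}\int\kappa'(s/r^2)\,\la w\wedge e,\ell\ra\,d\lambda(\ell'),
\end{equation}
where $\ell'$ is based at $y$.

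Extend $e$ to a $1$-form $\tilde e$ by radial parallel transport, so that $|d\tilde e|\lesssim\rho$. Test $T$ on $d(r^{-2}\kappa(s/r^2)\tilde e)$. Using \eqref{ball} and $\la u\wedge\tilde e,\ell'\ra=\la w\wedge e,\Pi\ell'\ra$, we get
\begin{equation}\label{t2}
r^{-4}\int\kappa'(s/r^2)\,\la w\wedge e,\Pi\ell'\ra\,d\lambda(\ell')=O\Big(r+r^{-3}\int_{B_{2r}(x)}|Q|\Big).
\end{equation}

To compare the two integrands, let $\delta=|\ell-\Pi\ell'|$, and split $w=w_1+w_2$ with $w_1\in\ell$ and $w_2\perp\ell$. The bivector $w_1\wedge e$ is a multiple of $\ell$ of norm at most $\rho$, and $\la\ell,\ell-\Pi\ell'\ra=\delta^2/2$. Also
$$|w_2|=|w\wedge\ell|\le|w\wedge\Pi\ell'|+\rho\delta=|u^\perp|+\rho\delta,$$
where $u^\perp$ is taken relative to $\ell'$. Therefore
$$|\la w\wedge e,\ell-\Pi\ell'\ra|\le|u^\perp|\,\delta+\tfrac32\rho\,\delta^2 .$$
Put $D_r(\ell)=r^{-4}\int_{\rho<2r}\delta^2\,d\lambda(\ell')$. Subtract \eqref{t2} from \eqref{t1} and apply the Cauchy--Schwarz inequality. Since $e$ was arbitrary,
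$$|\nabla^\ell\Theta_r|\lesssim E_r(x)^{1/2}D_r(\ell)^{1/2}+rD_r(\ell)+r+r^{-3}\int_{B_{2r}(x)}|Q| .$$

Now integrate in $\ell$. By \eqref{angular}, $\int D_r\,d\lambda$ is bounded. By Lemma \ref{density} and dominated convergence, $\int E_r\,d\mu\to0$. So the first three terms have integrals tending to $0$. By Fubini's theorem, the integral of the last term is the one in \eqref{Qsmall}.
\end{proof}

\begin{prop}\label{closed}
If $f\in C^1(\R)$ and $f(0)=0$, then $f(\theta)P$ is closed.
\end{prop}

\begin{proof}
For a smooth $1$-form $\alpha$, test $T$ on $d(f(\Theta_r)\alpha)$:
$$0=P\big(f(\Theta_r)\,d\alpha\big)+P\big(f'(\Theta_r)\,d\Theta_r\wedge\alpha\big)+Q\big(d(f(\Theta_r)\alpha)\big).$$
The first term tends to $(f(\theta)P)(d\alpha)$ by dominated convergence. The second tends to $0$ by Lemma \ref{tangential}, because $|\la d\Theta_r\wedge\alpha,\ell\ra|\le|\nabla^\ell\Theta_r||\alpha|$. Since $f(0)=0$,
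$$|f(\Theta_r)|+|d\Theta_r|\lesssim r^{-3}\mu(B_{2r}(\cdot)),$$
with a constant depending on $f$. So the third term tends to $0$ by \eqref{Qsmall}.
\end{proof}

\subsection{Integral cycles}
We need two results from geometric measure theory.

\begin{itemize}
\item[(R1)] \cite[Theorem 32.1]{Si} Let $S$ be a closed $2$-current of finite mass, whose mass measure has positive upper $2$-density almost everywhere. Then $S$ is integration over an oriented countably $2$-rectifiable set, with a positive real multiplicity.
\item[(R2)] \cite{RT} Let $S$ be an integer multiplicity rectifiable $2$-cycle in an almost complex $4$-manifold, whose oriented tangent planes are complex lines almost everywhere. Then $S$ is integration over a $J$-holomorphic subvariety, smooth away from isolated points, with locally constant multiplicity on its smooth part.
\end{itemize}

In \cite{RT}, $J$ is assumed to be locally compatible with a symplectic form, which always holds in dimension four \cite{Le}. One can also use \cite{DSS}, since $S$ is semicalibrated by $F$.

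A subvariety of $M$ is a finite union of curves. Two distinct curves meet in a finite set and have nonnegative intersection number \cite{MW}.

\begin{prop}\label{level}
For $c>0$ let $f_c(\tau)=1/\tau$ if $\tau>c$, and $f_c(\tau)=0$ otherwise. Then $S_c=f_c(\theta)P$ is a finite sum of distinct curves, each with multiplicity one.
\end{prop}

\begin{proof}
The function $f_c$ is a bounded pointwise limit of $C^1$ functions vanishing at $0$. By Proposition \ref{closed}, $S_c$ is a closed positive current. Its trace is $\nu=f_c(\theta)\mu$, which is comparable to its mass measure.

Let $x$ be a Lebesgue point of $f_c(\theta)$ with respect to $\mu$. By Lemma \ref{growth}, the density of $S_c$ at $x$ is $f_c(\theta(x))\theta(x)$. Hence $S_c$ has density $1$ at $\nu$-almost every point.

By (R1), $S_c$ is carried by a rectifiable set $\Sigma$ with some multiplicity $m>0$. Its orienting bivector is simple, and is a positive combination of complex lines, so it is a complex line. Thus $\nu=m\,\mathcal H^2|_\Sigma$. At almost every point, $\nu$ has an approximate tangent plane with multiplicity $m$, and by the normalization of $\kappa$ the density there equals $m$. So $m=1$ almost everywhere, and (R2) applies.
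\end{proof}

\subsection{Proof of Theorem \ref{siu}}
The trace of $S_c$ decreases as $c$ increases. So a curve that occurs in $S_c$ also occurs in $S_{c'}$ for all $c'<c$. Thus at most countably many curves $C_i$ occur. Let $a_i$ be the supremum of the $c$ for which $C_i$ occurs in $S_c$. Since $\int_0^\infty f_c(\tau)\,dc=1$ for every $\tau>0$,
$$\mathbf 1_{\{\theta>0\}}P=\int_0^\infty S_c\,dc=\sum_ia_i[C_i].$$
The total trace is at most $\mu(M)$, so the sum converges in mass.

Hence $R=\mathbf 1_{\{\theta=0\}}P+Q$ is closed, and therefore admissible. Its density is at most $\theta$, so it is diffuse. Propositions \ref{energy} and \ref{positivity} complete the proof. \qed

\section{The almost K\"ahler cone}

From now on $J$ is tamed by $\Omega$. In particular, every curve has a nonzero class.

\subsection{Tamed versus compatible}
We first recover the main theorem of \cite{OA}, by the concluding argument of that paper. Suppose $\Kc=\emptyset$. Lemma \ref{HB}(1) with $V=H_J^+$ gives a nonzero admissible $T=P+Q$ with $[T]=0$. By Theorem \ref{siu}, $0=[R]\cdot[T]\ge\|Q\|^2$. So $Q=0$ and $[T]\cdot[\Omega]=P(\Omega)>0$, a contradiction. We may therefore fix a compatible form $\omega$.

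The wedge product of a compatible form and a taming form is pointwise positive. Hence
\begin{equation}\label{pair}
a\cdot b>0\qquad\text{for }a\in\Kc,\ b\in\Kt .
\end{equation}

\subsection{Duality}

\begin{lemma}\label{nef}
Let $R=P+Q$ be a nonzero diffuse admissible current. Then $[R]\in\Nt\setminus\{0\}$, and $[R]\in\Nc$ if $Q=0$. A curve $C$ with $C^2\ge0$ lies in $\Nc$.
\end{lemma}

\begin{proof}
We have $[R]\cdot[\omega]=P(\omega)>0$, so $[R]\neq0$. By Proposition \ref{positivity}, $[R]$ pairs nonnegatively with every closed positive current. By Lemma \ref{HB}(2), $[R]+\epsilon[\omega]\in\Kt$ for all $\epsilon>0$. Thus $[R]\in\Nt$.

If $Q=0$, then $[R]$ pairs nonnegatively with every admissible current. So $[R]+\epsilon[\omega]\in\Kc$ by Lemma \ref{HB}(1).

If $C^2\ge0$, then $C$ pairs nonnegatively with all curves. By Theorem \ref{siu} it pairs nonnegatively with all admissible currents, and again $C+\epsilon[\omega]\in\Kc$.
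\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $a\in\Kc$. It is positive on curves. By \eqref{pair}, all classes of $H_J^+$ near $a$ are nonnegative on $\Nt$. The intersection form on $H_J^+$ is nondegenerate, so $a$ is positive on $\Nt\setminus\{0\}$.

Conversely, let $a\in H_J^+$ satisfy the two conditions. By Lemma \ref{nef} and the inclusion $\Nc\subset\Nt$, it is positive on all curves and on all nonzero diffuse admissible currents. By Theorem \ref{siu}, every nonzero admissible $T$ satisfies
$$a\cdot[T]=\sum a_i\,a\cdot C_i+a\cdot[R]>0 .$$
So $a\in\Kc$ by Lemma \ref{HB}(1).

(2) Necessity follows in the same way from \eqref{pair} and the openness of $\Kt$ in $H^2(M;\R)$. For sufficiency, decompose a nonzero closed positive current $T$. Its residual part $R$ has $Q=0$, so either $R=0$ or $[R]\in\Nc\setminus\{0\}$. As above $a\cdot[T]>0$, and Lemma \ref{HB}(2) gives $a\in\Kt$.
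\end{proof}

\begin{proof}[Proof of Corollary \ref{inflation}]
The condition is clearly necessary. Each $C_i$ pairs nonnegatively with $\Nt$, hence with $\Nc$, and with every other curve. So $a'$ inherits from $a$ all the remaining conditions of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kleiman}]
Let $a\in\Kt$. For some $\epsilon>0$, all classes near $a$ have representatives that tame every $J'$ with $\|J'-J\|_{C^0}<\epsilon$. These classes are nonnegative on $A_J^\epsilon$, so $a$ is positive on $\widehat A_J\setminus\{0\}$.

For the converse, note that $\widehat A_J$ is closed and contains $A_J$. By Theorem \ref{main}(2), it suffices to show that $[\omega]\in A_J^\epsilon$ for every compatible $\omega$ and every $\epsilon>0$. Let $\omega'$ be a symplectic form with rational class, so close to $\omega$ that some $\omega'$-compatible $J_1$ is within $\epsilon/2$ of $J$. By Donaldson's theorem \cite[Theorem 5]{D1}, for large divisible $k$ the class $k[\omega']$ is dual to a smooth surface $W_k$ whose oriented tangent planes are within $O(k^{-1/2})$ of $J_1$-complex lines. Modify $J_1$ by $O(k^{-1/2})$ along $W_k$ so that it preserves $TW_k$, and extend the modification with a cutoff. For large $k$, this makes $W_k$ holomorphic for some $J'$ within $\epsilon$ of $J$. So $[\omega']\in A_J^\epsilon$. Now let $\omega'\to\omega$.
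\end{proof}

\subsection{The Nakai--Moishezon question}

\begin{proof}[Proof of Theorem \ref{answer}(1)]
Here $H_J^+$ has signature $(1,b^-)$, so its classes of positive square form two opposite cones. Let $\mathcal P^+$ be the one containing $[\omega]$. By \eqref{pair}, $\Nt\subset\overline{\mathcal P^+}$. By the light cone lemma, every $a\in\mathcal P^+$ is positive on $\Nt\setminus\{0\}$. Theorem \ref{main} now gives
$$\Kc=\{a\in\mathcal P^+ : a\cdot C>0\text{ for all negative curves }C\}=\mathcal P^+\cap\PJ .$$
This set is convex, and it is open and closed in $\PJ$, so it is a component. Subtracting a closed anti-invariant form from $\Omega$ leaves it taming. So the $H_J^+$-component of $[\Omega]$ lies in $\mathcal P^+$, and the condition $a\cdot[\Omega]>0$ selects $\mathcal P^+$.

Suppose $b^+=1$. Then $h_J^-=0$ because $[\omega]^2>0$, and $\Kc\subset\Kt\subset\PJ$. We may take $[\Omega]$ rational. We use the following consequence of Seiberg--Witten theory and Gromov compactness \cite{LL,T1,T2}: when $b^+=1$, some positive multiple of a rational taming class is a positive combination of curves. It follows that $a\cdot[\Omega]>0$ for every $a\in\PJ$. Hence $\PJ\subset\mathcal P^+$ and $\PJ=\Kc$.
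\end{proof}

\begin{proof}[Proof of Theorem \ref{answer}(2)]
Let $U$ be the interior of $A_J^\vee$ in $H_J^+$. It contains $\Kc$, and its elements are positive on $\overline{A_J}\setminus\{0\}$.

Suppose that $\PJ$ is open and $A_J^\vee\subset\overline{A_J}$. Then $\PJ\subset U$ and $\Nt\subset A_J^\vee\subset\overline{A_J}$. Theorem \ref{main} gives $\PJ=\Kc$.

Conversely, suppose that $\Kc$ is a component of $\PJ$. We claim that it is closed in $U\setminus\{0\}$. Let $a\in U\setminus\{0\}$ be a limit of classes in $\Kc$. If $a^2>0$, then $a\in\PJ$, and hence $a\in\Kc$.

Assume instead that $a^2=0$. The function $x\mapsto x^2$ is a submersion at $a$, so $a$ has a neighborhood $N\subset U$ such that $N\cap\{x^2>0\}$ is connected. This set lies in $\PJ$ and meets $\Kc$, so it lies in $\Kc$. Since $H_J^+$ contains a positive definite plane, there is $v\in H_J^+$ with $v\cdot a=0$ and $v^2>0$. Then $a\pm\epsilon v\in\Kc$ for small $\epsilon>0$. Convexity gives $a\in\Kc$, contradicting $a^2=0$. This proves the claim.

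As $U\setminus\{0\}$ is connected, it equals $\Kc$, and so $A_J^\vee=\Nc$. Thus $\Kc\subset\PJ\subset\overline{\Kc}$. It follows that $\PJ$ is connected, so it equals the open set $\Kc$. Finally, any two classes in $A_J^\vee=\Nc$ pair nonnegatively by \eqref{pair}. Hence $A_J^\vee$ is contained in its own dual cone, which is $\overline{A_J}$.
\end{proof}

\subsection{Examples}
The first two examples prove Theorem \ref{answer}(3). We use throughout that self-dual forms of length $\sqrt2$ are exactly the fundamental forms of orthogonal almost complex structures inducing the given orientation. Closed anti-invariant forms for such a structure are self-dual and harmonic.

\subsubsection{Failure near K\"ahler surfaces}
Let $(M,J_0,\omega_0)$ be a K\"ahler surface with $p_g>0$, and let $Z\ne0$ be the space of real parts of holomorphic $2$-forms. The self-dual harmonic forms are $\R\omega_0\oplus Z$. Choose a $J_0$-anti-invariant form $\beta$ that vanishes at some point and is not pointwise orthogonal to any nonzero element of $Z$. As $Z$ is finite dimensional, this only requires prescribing $\beta$ at finitely many points. Let $J$ be the orthogonal structure whose fundamental form is a positive multiple of $\omega_0+\epsilon\beta$, with $\epsilon>0$.

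If $c\,\omega_0+\zeta$ is $J$-anti-invariant, where $\zeta\in Z$, then $2c+\epsilon\la\zeta,\beta\ra\equiv0$. This forces $c=0$ and then $\zeta=0$. So $h_J^-=0$.

Fix $\zeta\in Z$ with $[\zeta]^2>[\omega_0]^2$. Both forms $\omega_0\pm\zeta$ tame $J_0$, so they tame $J$ for small $\epsilon$, and $J$ is then almost K\"ahler. Their classes have negative product, so by \eqref{pair} neither lies in $\Kc$. Thus $\Kt$ is a connected subset of $\PJ$ strictly containing $\Kc$, and $\Kc$ is not a component. On the four-torus, the phenomenon $\Kt\ne\Kc+H_J^-$ was found in the revised version of \cite{OA}.

\subsubsection{A torus on which the criterion holds}
On $\R^4$ put
$$\omega_1=dx_{12}+dx_{34},\qquad\omega_2=dx_{13}+dx_{42},\qquad\omega_3=dx_{14}+dx_{23},$$
where $dx_{ij}=dx_i\wedge dx_j$. In $M=\R^4/\mathbb Z^4$ take generic translates of the six oriented coordinate tori. They form three mutually disjoint pairs, and the $i$-th pair is holomorphic for the structure with fundamental form $\omega_i$. Choose a smooth map $n$ from $M$ to the hemisphere $\{n\in S^2:n_1+n_2+n_3>0\}$ that equals the $i$-th basis vector on the $i$-th pair. The structure $J$ with fundamental form $\sum n_i\omega_i$ is tamed by $\omega_1+\omega_2+\omega_3$, and all six tori are curves.

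Their classes form a basis of $H^2(M;\R)$, so $h_J^-=0<b^+-1$. The dual basis is a permutation of this basis, so the cone $A$ that they generate is self-dual. Every other curve pairs nonnegatively with the six tori, and therefore lies in $A$. Hence $A_J=A_J^\vee=A$, and $\PJ$ is the interior of $A$. By Theorem \ref{answer}(2), $\Kc=\PJ$.

\subsubsection{The curves of $J$ do not determine the cone}\label{nocurves}
Keep the forms $\omega_i$, but let $M=\R^4/\Lambda$, where the lattice is so generic that $\omega_3$ is nonzero on every nonzero class of $H_2(M;\mathbb Z)$. Let $\alpha:M\to(-\pi/2,\pi/2)$ be a nonconstant smooth function with range $[\alpha_0,\alpha_1]$. Let $J$ have fundamental form $\cos\alpha\,\omega_1+\sin\alpha\,\omega_2$.

Then $J$ is tamed by $\omega_1$, and its closed anti-invariant forms are the multiples of $\omega_3$. So $H_J^+=[\omega_3]^\perp$ does not depend on $\alpha$. Since $\omega_3$ vanishes on curves, there are no curves.

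The form $\cos\gamma\,\omega_1+\sin\gamma\,\omega_2$ tames $J$ whenever $\alpha_1-\pi/2<\gamma<\alpha_0+\pi/2$. By \eqref{pair}, for $a\in\Kc$ the vector $(a\cdot[\omega_1],a\cdot[\omega_2])$ is nonzero and has argument in $[\alpha_0,\alpha_1]$. Two functions $\alpha$ with disjoint ranges therefore give structures with a common taming form, the same $H_J^+$ and no curves, whose almost K\"ahler cones are nonempty and disjoint. So the cone $\Nt$ in Theorem \ref{main}(1) cannot be replaced by data depending only on $H_J^+$, a taming class and the $J$-holomorphic curves.

\end{document}
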